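\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bT}{\mathbb T}
\newcommand{\bD}{\mathbb D}
\newcommand{\bR}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ii}{{\rm i}}

\begin{document}

\title{The Szeg\H{o} minimum\\ and the dimension of singular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the rate of decay in the Szeg\H{o} minimum problem controls the Hausdorff and packing dimensions of almost all Aleksandrov measures, and we find the exact thresholds. The same method extends the Deift--Killip theorem beyond square summable potentials and gives the exact size a potential must have to produce localization.
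\end{abstract}

\section{Introduction}

Let $\rho$ be a probability measure with infinite support on the unit circle $\bT$, and let
\[
e_n(\rho)^2=\min_{Q\ {\rm monic},\ \deg Q=n}\int_\bT|Q|^2\dd\rho,
\qquad \Omega_n=\log\frac1{e_n(\rho)^2}\,.
\]
If the sequence $\Omega_n$ is bounded then, by Szeg\H{o}'s theorem, $\rho$ has an almost everywhere positive density. We ask what is left of this theorem when $\Omega_n\to\infty$. At first sight, nothing is left: Borichev, Kononova and Sodin~\cite{BKS} exhibit atomic measures for which $e_n$ decays arbitrarily slowly (see also~\cite[Section~2.10]{Simon}). However, $\rho$ shares the numbers $e_n$ with all its Aleksandrov measures $\rho_\tau$, $\tau\in\bT$. For almost all members of this family, the question has a sharp answer.

Our first result (Theorem~\ref{thm:H}) extends Szeg\H{o}'s theorem to a whole scale of Hausdorff measures. In particular, almost every $\rho_\tau$ has Hausdorff dimension one provided that
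\[
\sum_{n\ge2}\frac{\Omega_n-\Omega_{n-1}}{\log n}<\infty,
\]
while any rate of growth violating this condition allows all $\rho_\tau$ to have dimension zero.

The packing dimension survives longer (Theorem~\ref{thm:P}). If $e_n^2\ge n^{-\gamma}$ for infinitely many $n$, then its mean value is at least $1-\gamma$, and this bound is attained. Almost all $\rho_\tau$ can be atomic only if $e_n^2\le n^{-1+o(1)}$, and this is also exact. Then, for an arbitrary measure $\rho$, we express the local dimensions of almost all $\rho_\tau$ through the orthonormal polynomials of $\rho$ (Theorem~\ref{thm:growth}).

In the last section we turn to discrete Schr\"odinger operators on the half-line. By a theorem of Deift and Killip~\cite{DK}, the absolutely continuous spectrum persists for every potential $V\in\ell^2$. For slower decay, the dimension of spectral measures has been found for special models, chiefly random and sparse ones~\cite{JL,KLS,Zlatos}. Theorems~\ref{thm:SH} and~\ref{thm:SP} apply to all bounded potentials. For almost every boundary condition, the spectral measure on $(-2,2)$ has Hausdorff dimension one if $\sum V_n^2/\log n<\infty$, and packing dimension one if $V_n=o(n^{-1/2})$. If $|V_n|\le\la n^{-1/2}$ with $\la<\sqrt2$, then the spectrum cannot be pure point for almost every boundary condition. The two conditions and the constant $\sqrt2$ are best possible.

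Throughout, $m$ is the normalized Lebesgue measure on $\bT$, $P[\,\cdot\,]$ is the Poisson integral, and $I(t,\delta)=\{s\colon|s-t|<\delta\}$. We write $A\lesssim B$ if $A\le CB$ with a constant $C$, and $A\simeq B$ if $A\lesssim B\lesssim A$. A subscript $t$ means that the constant may depend on $t$. The lower and upper \emph{local dimensions} of a measure $\nu$ at $t$ are the lower and upper limits of $\log\nu(I(t,\delta))/\log\delta$ as $\delta\to0$. We say that $\nu$ has Hausdorff (respectively, packing) dimension $d$ if its lower (respectively, upper) local dimension equals $d$ $\nu$-a.e. Then $\nu$ is carried by a set of that dimension and vanishes on all sets of smaller dimension~\cite[Chapter~10]{Falconer}.

\section{Aleksandrov measures and the Szeg\H{o} minimum}

\subsection{Aleksandrov measures}

The facts collected here can be found in~\cite[Chapters 1, 3, 10]{Simon}. Define analytic functions $F$ and $b$ in the unit disk $\bD$, and probability measures $\rho_\tau$, by
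\[
F(z)=\int_\bT\frac{t+z}{t-z}\dd\rho(t)=\frac{1+b(z)}{1-b(z)},\qquad
\int_\bT\frac{t+z}{t-z}\dd\rho_\tau(t)=\frac{\tau+b(z)}{\tau-b(z)}\,.
\]
Aleksandrov's formula says that
\begin{equation}\label{eq:aver}
\int_\bT\rho_\tau\dd m(\tau)=m.
\end{equation}
Thus, whatever holds $m$-a.e.\ also holds $\rho_\tau$-a.e.\ for a.e.\ $\tau$.

Let $\phi_n$ be the orthonormal polynomials of $\rho$, let $\phi_n^*$ be the reversed polynomials, and let $\al_j$ be the Verblunsky coefficients, which may be arbitrary points of $\bD$. Then
\[
\begin{pmatrix}\phi_{j+1}^*\\ z\phi_{j+1}\end{pmatrix}
=A_j\begin{pmatrix}\phi_j^*\\ z\phi_j\end{pmatrix},\qquad
A_j(z)=\frac1{\sqrt{1-|\al_j|^2}}\begin{pmatrix}1&-\al_j\\-\bar\al_jz&z\end{pmatrix}.
\]
The polynomial $\phi_n^*$ has no zeros in $\overline\bD$, and
\[
\Omega_n=\log|\phi_n^*(0)|^2=-\sum_{j<n}\log(1-|\al_j|^2).
\]
The coefficients of $\rho_\tau$ are $\bar\tau\al_j$, so $e_n(\rho_\tau)=e_n(\rho)$. The coefficients $\al_0,\ldots,\al_{n-1},0,0,\ldots$ correspond to the measure $|\phi_n|^{-2}m$, and
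\begin{equation}\label{eq:BS}
\int_\bT|Q|^2\dd\rho=\int_\bT\frac{|Q|^2}{|\phi_n|^2}\dd m,\qquad \deg Q\le n.
\end{equation}

\subsection{Two lemmas}

The link between $e_n$ and the measures $\rho_\tau$ is the function
\begin{equation}\label{eq:U}
U(t,\delta)=\log\frac1{1-|b(z)|^2}=\log\frac{|1+F(z)|^2}{4\Re F(z)},\qquad z=(1-\delta)t,\quad 0<\delta<1.
\end{equation}
It does not change when $\rho$ is replaced by $\rho_\tau$. By the Schwarz--Pick lemma, $0\le U\le\log\frac1\delta$, and $U$ changes by $O(1)$ when $\delta$ changes by a bounded factor. Since $F$ has finite radial limits a.e.,
\begin{equation}\label{eq:UF}
e^{-U(t,\delta)}\simeq_t\Re F((1-\delta)t)\qquad\text{for $m$-a.e. } t.
\end{equation}

The first lemma refines the familiar relation between the dimension of a measure and the growth of its Cauchy transform, cf.~\cite{DJLS,JLT}.

\begin{lemma}\label{lemma:density}
For every $\tau$ and for $\rho_\tau$-a.e.\ $t$,
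\[
\log\frac{\rho_\tau(I(t,\delta))}\delta=U(t,\delta)+O_t\bigl(\log(2+U(t,\delta))\bigr),\qquad 0<\delta<1.
\]
\end{lemma}

\noindent{\em Proof of Lemma~\ref{lemma:density}}:
We may assume that $\tau=1$. Put $D=\rho(I(t,\delta))/\delta$ and $W=|1+F(z)|\ge1$. Then
\begin{equation}\label{eq:chain}
D\lesssim\Re F(z)\le W\le\frac{W^2}{\Re F(z)}=4e^U,
\end{equation}
which gives the upper bound.

For $j\ge1$, let $O_j$ be the union of all arcs $I(t,\delta)$ for which $e^{j-1}\le W<e^j$ and $D\le e^j/j^2$. On $O_j$, the non-tangential maximal function of $1+F$ is at least $e^{j-1}$. By the weak type estimate for Cauchy integrals of measures, $m(O_j)\lesssim e^{-j}$. Each compact subset of $O_j$ is covered by finitely many of these arcs with multiplicity at most two. Hence $\rho(O_j)\lesssim j^{-2}$, and $\rho$-a.e.\ $t$ belongs to finitely many sets $O_j$. Also, $\inf_\delta D>0$ for $\rho$-a.e.\ $t$. For such points, $W\lesssim_tD\log^2(eW)$ for all $\delta$. By~\eqref{eq:chain},
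\[
e^U\lesssim W^2/D\lesssim_tD\log^4(eW)\lesssim D\,(2+U)^4,
\]
proving the lower bound. \hfill$\Box$

\medskip
Let $\underline d(t)$ and $\overline d(t)$ be the lower and upper limits of $1-U(t,\delta)/\log\frac1\delta$ as $\delta\to0$. By Lemma~\ref{lemma:density}, \emph{for every $\tau$, these two functions coincide $\rho_\tau$-a.e.\ with the local dimensions of $\rho_\tau$}.

The second lemma says that, down to the scale $1/n$, the function $U$ has a harmonic majorant of mass $\Omega_n+O(1)$.

\begin{lemma}\label{lemma:major}
For each $n\ge1$, there is a function $g_n\ge0$ with $\int_\bT g_n\dd m=\Omega_n$ such that
\[
U(t,\delta)\le P[g_n]((1-\delta)t)+C,\qquad t\in\bT,\quad \delta\ge\tfrac1{n+1},
\]
where $C$ is a numerical constant.
\end{lemma}

\noindent{\em Proof of Lemma~\ref{lemma:major}}:
For a M\"obius map $S$ with $\overline{S(\bD)}\subset\bD$, let $r(S)$ be the pseudo-hyperbolic radius of the disk $S(\bD)$. The annulus $\bD\setminus\overline{S(\bD)}$ has modulus $\frac1{2\pi}\log\frac1{r(S)}$, so Gr\"otzsch's inequality gives
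\begin{equation}\label{eq:G}
r(S\circ S')\le r(S)\,r(S').
\end{equation}

Fix $z=(1-\delta)t$ and put $S_j(w)=z(\al_j+w)/(1+\bar\al_jw)$, $S=S_0\circ\dots\circ S_{n-1}$. By the Schur algorithm and the Geronimus theorem, $b(z)\in S(\bD)$, while $b_n(z)=S(0)$ is the function $b$ of the measure $|\phi_n|^{-2}m$. By~\eqref{eq:G}, $r(S)\le|z|^n\le\frac12$. Therefore, $1-|b(z)|^2\simeq1-|b_n(z)|^2$.

The function $-\log(1-|b_n|^2)$ is subharmonic in $\bD$ and continuous in $\overline\bD$. So it does not exceed the Poisson integral of its boundary values, which are
\begin{equation}\label{eq:gn}
g_n=\log|\phi_n^*|^2-\log|1-b_n|^2.
\end{equation}
The right-hand side is harmonic in $\bD$ and equals $\Omega_n$ at the origin. \hfill$\Box$

\section{Measures with slow decay of $e_n$}

Let $\omega$ be a continuous, increasing, concave and unbounded function on $[0,\infty)$ with $0\le\omega(s)\le s$. We consider the Hausdorff measures with the gauge functions
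\[
h_\eps(\delta)=\delta\exp\bigl(\eps\,\omega(\log\tfrac1\delta)\bigr),\qquad0<\eps<1.
\]

\begin{theorem}\label{thm:H}\mbox{}

\smallskip\noindent{\bf (A)} Suppose that
\begin{equation}\label{eq:cond}
\sum_{n\ge2}\frac{\Omega_n-\Omega_{n-1}}{\omega(\log n)}<\infty.
\end{equation}
Then, for a.e.\ $\tau$ and every $\eps$, the measure $\rho_\tau$ vanishes on all sets of finite $h_\eps$-measure.

\smallskip\noindent{\bf (B)} Let $\Omega_n^*\ge0$ be any non-decreasing sequence for which the series~\eqref{eq:cond} diverges. Then there is a measure $\rho$ with $e_n(\rho)^2\ge e^{-\Omega_n^*}$ for all $n$, such that, for every $\tau$ and every $\eps$, the measure $\rho_\tau$ is carried by a set of zero $h_\eps$-measure.
\end{theorem}

The limiting case of a bounded $\omega$ corresponds to Szeg\H{o}'s condition and to the Lebesgue measure. At the other end of the scale, $\omega(s)=s$ gives $h_\eps(\delta)=\delta^{1-\eps}$. For example, the bound
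\[
e_n(\rho)\ge\exp\Bigl(-\frac{\log n}{(\log\log n)^p}\Bigr),\qquad n\ge n_0,
\]
forces almost all $\rho_\tau$ to have Hausdorff dimension one when $p>1$, and allows all of them to have dimension zero when $p\le1$.

Both parts of the proof use the following scales. Given an integer $q\ge2$, define $x_k$ by $\omega(\log x_k)=q^k$, and let $n_k=[x_k]$. By the assumptions on $\omega$,
\begin{equation}\label{eq:xk}
\log x_k\ge q^k,\qquad \log x_k\ge q\log x_{k-1}.
\end{equation}
Condition~\eqref{eq:cond} is equivalent to the convergence of $\sum_kq^{-k}(\Omega_{n_k}-\Omega_{n_{k-1}})$, and also to that of $\sum_kq^{-k}\Omega_{n_k}$.

We also use the Rogers--Taylor density theorem (see~\cite[Chapter~3]{Rogers}). If $\nu(I(t,\delta))/h(\delta)\to0$ $\nu$-a.e., then $\nu$ vanishes on sets of finite $h$-measure. If the upper limit of this ratio is infinite $\nu$-a.e., then $\nu$ is carried by a set of zero $h$-measure.

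\subsection{Proof of (A)}

Take $q=2$ and put $g_k^*(t)=\sup_{r<1}P[g_{n_k}](rt)$. By the Hardy--Littlewood theorem, for every $\eta>0$,
\[
\sum_km\{g_k^*>\eta2^k\}\lesssim\eta^{-1}\sum_k2^{-k}\Omega_{n_k}<\infty.
\]
Hence $g_k^*(t)=o(2^k)$ a.e. For $x_{k-1}\le1/\delta\le x_k$, Lemma~\ref{lemma:major} gives $U(t,\delta)\le g_k^*(t)+C$, while $\omega(\log\frac1\delta)\ge2^{k-1}$. Thus $U(t,\delta)=o(\omega(\log\frac1\delta))$ for $m$-a.e.\ $t$. It remains to apply~\eqref{eq:aver} and Lemma~\ref{lemma:density}. \hfill$\Box$

\subsection{Proof of (B)}

By Lemma~\ref{lemma:density}, it suffices to choose the coefficients $\al_j$ so that $\Omega_n\le\Omega_n^*$ and
\begin{equation}\label{eq:goal}
\limsup_{\delta\to0}\frac{U(t,\delta)}{\omega(\log\frac1\delta)}\ge1\qquad\text{for every }t\in\bT.
\end{equation}
We will make $U$ of size $q^k$ on an arc of length $2a$, increasing $\Omega_n$ by only $O(aq^k)$. The divergence of~\eqref{eq:cond} will let such arcs cover the circle infinitely many times.

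\subsubsection{A lower bound for $U$}

Let $\phi_j^\tau$ be the orthonormal polynomials of $\rho_\tau$, and let $T_j=A_{j-1}\cdots A_0$. For $t\in\bT$, both coordinates of the vector $T_j(t)(1,\bar\tau t)^{\sf T}$ have modulus $|\phi_j^\tau(t)|$. Since $T_j(t)$ is a unimodular multiple of a matrix in $SU(1,1)$,
\begin{equation}\label{eq:minmax}
\max_\tau|\phi_j^\tau(t)|=\|T_j(t)\|,\qquad\min_\tau|\phi_j^\tau(t)|=\|T_j(t)\|^{-1}.
\end{equation}
Next, apply the extremal property of the Christoffel function to the polynomial $Q(s)=L^{-1}\sum_{j<L}(s\bar t)^j$, and use~\eqref{eq:chain}. For every $\tau$, we get
\begin{equation}\label{eq:Chr}
\Bigl(\sum_{j<L}|\phi_j^\tau(t)|^2\Bigr)^{-1}\le\int_\bT|Q|^2\dd\rho_\tau
\lesssim\frac1L\,P[\rho_\tau]\bigl((1-\tfrac1L)t\bigr)\lesssim\frac1L\,e^{U(t,1/L)}.
\end{equation}

\subsubsection{A barrier}

Suppose that $\al_j=a\bar\zeta^{\,j}$ for $N\le j<N+\ell$, where $\zeta\in\bT$ and $0<a\le\frac12$. Then $\|A_j\|\le e^{2a}$ on $\bT$. For $t=\zeta e^{2\ii\eta}$,
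\[
\begin{pmatrix}1&0\\0&\bar\zeta^{\,j+1}\end{pmatrix}A_j(t)\begin{pmatrix}1&0\\0&\zeta^j\end{pmatrix}=e^{\ii\eta}X,\qquad
X=\frac1{\sqrt{1-a^2}}\begin{pmatrix}e^{-\ii\eta}&-ae^{-\ii\eta}\\-ae^{\ii\eta}&e^{\ii\eta}\end{pmatrix}.
\]
Let $|\eta|\le a/2$. Then $\det X=1$ and $\frac12\operatorname{tr}X\ge1+a^2/4$, so $X$ has eigenvalues $e^{\pm\kappa}$ with $a/2\le\kappa\le2a$. Since $\|X-{\rm Id}\|\lesssim a$, the spectral projections $\Pi_\pm=\pm(X-e^{\mp\kappa})/(2\sinh\kappa)$ have norms $\lesssim1$. Writing $X^jv=e^{-\kappa(\ell-j)}\Pi_+X^\ell v+e^{-\kappa j}\Pi_-v$, we obtain
\begin{equation}\label{eq:barrier}
\|X^\ell\|^2\ge e^{a\ell},\qquad|X^jv|\lesssim|v|+|X^\ell v|\quad(0\le j\le\ell).
\end{equation}

\subsubsection{Placing the barriers}

We proceed in rounds numbered by $q=2,3,\ldots$; all coefficients outside the barriers are zero. Suppose that the previous rounds have fixed $\al_j$ for $j<n^*$, with $\Omega_n\le\Omega_n^*$ for $n\le n^*$. In round $q$ we use only sufficiently large indices $k$; in particular, $n_{k-2}\ge n^*$. Put
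\[
a_k=\min\Bigl(\frac12,\ \frac{\Omega^*_{n_{k-1}}-\Omega^*_{n_{k-2}}}{3q^k}\Bigr).
\]
The series $\sum a_k$ diverges, even after we drop the terms with $a_k<q^{-k}$. Choose finitely many of the remaining indices $k$, and points $\zeta_k$, so that the arcs $\{|\arg(t/\zeta_k)|\le a_k\}$ cover $\bT$. For each chosen $k$, place a barrier with
\[
a=a_k,\quad\zeta=\zeta_k,\quad N=n_{k-1},\quad\ell=\lceil q^k/a_k\rceil.
\]
Put $L=n_k$. By~\eqref{eq:xk}, $\ell\le2q^{2k}\le N$ and $L/N\ge\frac12\exp(q^k-q^{k-1})\ge2$. So the barriers do not overlap. The round ends at the largest of the numbers $L$.

The $k$-th barrier starts at $n_{k-1}$ and increases $\Omega_n$ by at most
\[
\tfrac43a_k^2\ell\le3a_kq^k\le\Omega^*_{n_{k-1}}-\Omega^*_{n_{k-2}}.
\]
Hence the inequality $\Omega_n\le\Omega_n^*$ is preserved.

Now let $t$ belong to the $k$-th arc. The barrier with index $i$ increases $\log\|T_j\|$ by at most $4q^i$. As $k$ is large, $\|T_j(t)\|\le\Lambda=\exp(9q^{k-1})$ for $j\le N$. By~\eqref{eq:minmax} and~\eqref{eq:barrier}, there is $\tau$ such that $|\phi^\tau_{N+\ell}(t)|^2\le\Lambda^2e^{-q^k}$. The value $|\phi_j^\tau(t)|$ stays the same for $N+\ell\le j\le L$. For $j\le N+\ell$ it is $\lesssim\Lambda$, again by~\eqref{eq:minmax} and~\eqref{eq:barrier}. Therefore,
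\[
\frac1L\sum_{j<L}|\phi_j^\tau(t)|^2\lesssim\Lambda^2\Bigl(\frac NL+e^{-q^k}\Bigr)\lesssim\exp\bigl(-q^k+19q^{k-1}\bigr).
\]
By~\eqref{eq:Chr}, $U(t,1/L)\ge(1-19/q)q^k-C$, whereas $\omega(\log L)\le q^k$. Every $t$ is covered in every round, so~\eqref{eq:goal} follows. \hfill$\Box$

\section{Measures with power decay of $e_n$}

By~\eqref{eq:aver}, the integral $\int\overline d\dd m=\iint\overline d\dd\rho_\tau\dd m(\tau)$ is the mean packing dimension of the Aleksandrov measures.

\begin{theorem}\label{thm:P}\mbox{}

\smallskip\noindent{\rm (i)} Let $\gamma=\liminf\Omega_n/\log n$. Then
\[
\int_\bT\overline d\dd m\ge1-\gamma.
\]
In particular, the mean mass of the atomic part of $\rho_\tau$ does not exceed $\gamma$.

\smallskip\noindent{\rm (ii)} Let $(\Omega_n^*)$ be a real sequence. A measure $\rho$ such that $e_n(\rho)^2\gtrsim e^{-\Omega_n^*}$ and almost all $\rho_\tau$ are atomic exists if and only if $\liminf\Omega_n^*/\log n\ge1$.

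\smallskip\noindent{\rm (iii)} Suppose that $\al_j\to0$ and that, along some sequence $n\to\infty$, the measures
\[
\frac1{\log n}\Bigl|\sum_{j<n}\al_jt^j\Bigr|^2\dd m(t)
\]
converge weakly to a finite measure $\sigma$. Then $\overline d\ge1-\sigma'$ $m$-a.e., where $\sigma'$ is the density of the absolutely continuous part of $\sigma$.
\end{theorem}

\subsection{Examples to Theorem~\ref{thm:P}}

\subsubsection{}
Let $\mu_k$ be the uniform probability measure on the roots of unity of order $2^k$. For $0<\gamma\le1$, consider the probability measure $\rho=c\sum_{k\ge1}2^{-\gamma k}\mu_k$, which is limit-invariant in the sense of~\cite{BKS}. Then $e_n(\rho)^2\simeq n^{-\gamma}$ and $\underline d=\overline d=1-\gamma$ a.e. Thus (i) is sharp. Rank one perturbations of similar measures were studied in~\cite{DJLS}.

\smallskip\noindent{\em Proof}:
The estimate of $e_n$ is obtained as in~\cite{BKS}: we have $e_n(\mu_k)=1$ for $2^k>n$, and $z^{2^j}-1$ vanishes on the support of $\mu_k$ for $k\le j$. By the Borel--Cantelli lemma,
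\begin{equation}\label{eq:BC}
|1-t^{2^k}|\gtrsim_tk^{-2}\qquad\text{for a.e. }t.
\end{equation}
Since $P[\mu_k](z)=(1-|z|^{2^{k+1}})/|1-z^{2^k}|^2$, for these $t$ we have
\[
\min(1,2^k\delta)\lesssim P[\mu_k]((1-\delta)t)\lesssim_tk^4\min(1,2^k\delta).
\]
Hence $\Re F((1-\delta)t)=\delta^{\gamma+o(1)}$, and we apply~\eqref{eq:UF}. \hfill$\Box$

\subsubsection{}
Let $\al_j=\la\xi_j/\sqrt j$ for large $j$, where $\la>0$ and $(\xi_j)$ is a bounded sequence whose autocorrelations exist. Comparing Fourier coefficients, we see that $\sigma$ is $\la^2$ times the spectral measure of $(\xi_j)$. If that measure is singular, as it is for almost periodic sequences and for the Thue--Morse sequence, then almost all $\rho_\tau$ have packing dimension one, however large $\la$ is.

\subsection{Proof of (i)}

By Lemma~\ref{lemma:major}, $\int U(t,1/n)\dd m(t)\le\Omega_n+C$. Fatou's lemma gives $\int(1-\overline d)\dd m\le\gamma$. The atoms of every $\rho_\tau$ lie in the set $\{\overline d=0\}$. This set has measure at most $\gamma$, and~\eqref{eq:aver} completes the proof. \hfill$\Box$

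\subsection{Proof of (ii)}

The necessity follows from (i). For the sufficiency, we use the theorem of Simon and Wolff~\cite{SW} (for the circle, see~\cite[Section~10.2]{Simon}): for a.e.\ $\tau$, the measure $\rho_\tau$ is atomic on the set where
\[
G(t)=\int\frac{{\rm d}\rho(s)}{|s-t|^2}<\infty.
\]
Take integers $k\le p_k\le k^2$ such that $\eta_k=\sqrt{k/p_k}\to0$, and consider the probability measure
\[
\rho=c\sum_{k\ge1}v_k\,\mu_k,\qquad v_k(e^{\ii\theta})=k^{-6}\bigl(2^{-k}+\cos^{2p_k}(\theta/2)\bigr).
\]
In a neighbourhood of any point $t\ne1$, we have $v_k\lesssim_tk^{-6}2^{-k}$. Since $\int|s-t|^{-2}\dd\mu_k(s)=2^k|1-t^{2^k}|^{-2}$, estimate~\eqref{eq:BC} shows that $G<\infty$ a.e.

Let $2^{k-2}\le n<2^{k-1}$ with $k$ large, and let $Q$ be monic of degree $n$. The trigonometric polynomial $|Q|^2v_k$ has degree less than $2^k$. Hence, by Jensen's inequality,
\[
\int|Q|^2v_k\dd\mu_k=\int|Q|^2v_k\dd m\ge\exp\int\log v_k\dd m.
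\]
We have $v_k\ge k^{-6}2^{-k}$ everywhere, and $v_k\ge k^{-6}e^{-k/3}$ for $|\theta|\le\eta_k$. Therefore,
\[
\Omega_n\le\log n+6\log k-\tfrac1{10}k\eta_k+O(1).
\]
Since $\Omega_n^*\ge\log n-o(k)$, we get $\Omega_n\le\Omega_n^*+O(1)$, provided that $\eta_k$ tends to zero slowly enough. \hfill$\Box$

\subsection{Proof of (iii)}

Let $n$ run through the given sequence, so that $\sum_{j<n}|\al_j|^2=O(\log n)$. Fix $z\in\bD$ and put $w_j=z\phi_j(z)/\phi_j^*(z)$. By~\eqref{eq:gn} and the recurrence,
\[
P[g_n](z)=\Omega_n+2\sum_{j<n}\log|1-\al_jw_j|+O(1),\qquad w_{j+1}=z\,\frac{w_j-\bar\al_j}{1-\al_jw_j}\,.
\]
Since $|w_{j+1}|\le|z|(|w_j|+|\al_j|)$, we have $w_j\to0$ and $\sum_{j<n}|w_j|^2=O(\log n)$. The numbers $\Delta_j=w_j+\sum_{i<j}\bar\al_iz^{j-i}$ satisfy $\Delta_{j+1}=z\Delta_j+\al_jw_jw_{j+1}$, whence $\sum_{j<n}|\Delta_j|^2=o(\log n)$. Expanding the logarithms and using the Cauchy--Schwarz inequality, we find that
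\[
P[g_n](z)=\sum_{j<n}|\al_j|^2+2\Re\sum_{i<j<n}\al_j\bar\al_iz^{j-i}+o(\log n).
\]
The main term is the Poisson integral of $|\sum_{j<n}\al_jt^j|^2$. So the positive measures $(\log n)^{-1}g_n\,m$ converge weakly to $\sigma$. For every continuous $\chi\ge0$, Lemma~\ref{lemma:major} and Fatou's lemma now give
\[
\int\chi\,(1-\overline d)\dd m\le\lim\frac1{\log n}\int P[\chi]\bigl((1-\tfrac1n)t\bigr)g_n(t)\dd m(t)=\int\chi\dd\sigma.
\]
That is, $(1-\overline d)\,m\le\sigma$. \hfill$\Box$

\section{Growth of orthonormal polynomials}

The geometric mean of $|\phi_k|^{-2}$ on $\bT$ equals $e_k^2$. Using these functions in place of their means, we get a two-sided estimate, valid for every measure. Put
\[
S_n(t)=\sum_{k=1}^n|\phi_k(t)|^{-2}.
\]

\begin{theorem}\label{thm:growth}
For every $\rho$ and for a.e.\ $\tau$, the following holds.

\smallskip\noindent{\bf (A)} For $\rho_\tau$-a.e.\ $t$,
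\[
\rho_\tau\bigl(I(t,1/n)\bigr)=\frac{(\log n)^{O(1)}}{S_n(t)},\qquad n\to\infty.
\]
In particular, the local dimensions of $\rho_\tau$ are the lower and upper limits of $\log S_n/\log n$.

\smallskip\noindent{\bf (B)} The measure $\rho_\tau$ is atomic on the set where $\sum_k|\phi_k(t)|^{-2}\log^6k<\infty$.
\end{theorem}

In contrast to the subordinacy theory of Jitomirskaya and Last~\cite{JL}, no information about a decaying solution of the recurrence is needed. Part (B) is a converse, up to the logarithm, of an observation of Simon and Stolz~\cite{SS}: by the constancy of the Wronskian, $\sum_k|\phi_k(t)|^{-2}<\infty$ at each atom of $\rho_\tau$, $\tau\ne1$.

\subsection{Proof of Theorem~\ref{thm:growth}}

Write $R_k=|\phi_k|^2$. For $N=2^j$, put
\[
Y_j(t)=\sum_{N\le k<2N}\frac1{R_k(t)},\qquad G_j(t)=\int\frac{{\rm d}\rho(s)}{|s-t|^2+N^{-2}}\,.
\]
Then $G_j\le G_{j+1}\le4G_j$ and $G_j\to G$. By~\eqref{eq:UF}, $G_j(t)\simeq_tNe^{-U(t,1/N)}$ a.e. We will show that, for a.e.\ $t$ and all $J\ge1$,
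\begin{equation}\label{eq:two}
Y_J(t)\lesssim_tJ^2G_J(t),\qquad G_J(t)\lesssim_t\sum_{1\le j\le J}j^6\,Y_j(t).
\end{equation}
These estimates give $\log S_n(t)=\log n-U(t,1/n)+O_t(\log\log n)$ a.e. So (A) follows from Lemma~\ref{lemma:density} and~\eqref{eq:aver}. Part (B) follows from the second estimate and the Simon--Wolff theorem.

\subsubsection{The first estimate in~\eqref{eq:two}}

Given $t$, take a polynomial $Q$ of degree less than $N$ such that
\begin{equation}\label{eq:Q}
|Q|\ge\tfrac12\ \text{ on }I(t,c/N),\qquad|Q(s)|\lesssim\frac1{1+N|s-t|}\ \text{ on }\operatorname{supp}\rho.
\end{equation}
The polynomial used in~\eqref{eq:Chr}, with $L=N$, will do. Summing~\eqref{eq:BS} over the degrees in $[N,2N)$, we get
\[
\int_{I(t,c/N)}Y_j\dd m\lesssim N\int|Q|^2\dd\rho\lesssim\frac{G_j(t)}N\,.
\]
So the integral of $Y_j/G_j$ over any arc of length less than $c/N$ is $\lesssim1/N$. Hence $\int Y_j/G_j\dd m\lesssim1$, and the series $\sum_jj^{-2}Y_j/G_j$ converges a.e.

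\subsubsection{The second estimate in~\eqref{eq:two}}

Let $K=\sum_{N\le k<2N}R_k$, so that $Y_j\ge N^2/K$ and $\int K\dd\rho\lesssim N$. The function $K$ is the modulus of an algebraic polynomial with at most $4N$ zeros $z_i$. Put $r=r_j=2^{-j}j^{-3}$. Outside a set of measure $O(j^{-2})$, we have
\[
\min_i|t-z_i|\ge2r,\qquad\sum_i\frac r{|t-z_i|}\le1,\qquad\int_{I(t,r)}K\dd\rho\le1.
\]
Indeed, the first and the third conditions fail on sets of measure $O(Nr)$. On the set where the first one holds, the sum in the second one has integral $O(Nr\log\frac1r)$.

Thus, for a.e.\ $t$, all three conditions hold for $j\ge j_0(t)$. Then, for $s\in I(t,r)$,
\[
K(s)\ge K(t)\prod_i\Bigl(1-\frac r{|t-z_i|}\Bigr)\ge e^{-2}K(t).
\]
Consequently, $\rho(I(t,r_j))\le e^2/K(t)\le e^2\,4^{-j}Y_j(t)$. Splitting the integral $G_J$ at the distances $r_j$ from $t$, we obtain
\[
G_J(t)\lesssim r_{j_0}^{-2}+\sum_{j_0\le j\le J}\frac{\rho(I(t,r_j))}{r_j^2}\lesssim_t\sum_{1\le j\le J}j^6\,Y_j(t),
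\]
which completes the proof. \hfill$\Box$

\section{Schr\"odinger operators}

Let $(V_n)_{n\ge1}$ be a bounded real sequence, and let
\[
(Hu)_n=u_{n+1}+u_{n-1}+V_nu_n,\qquad n\ge1,\quad u_0=0.
\]
In this section, $\rho$ is the spectral measure of $H$ for the first basis vector. For $\tau\in\bR$, $\rho_\tau$ is the spectral measure for the boundary condition $u_0=\tau u_1$, that is, with $V_1$ replaced by $V_1+\tau$. Constants may depend on $\sup|V_n|$.

As we check in Section~\ref{sec:line}, there are again functions $\underline d$ and $\overline d$ which give the local dimensions of every $\rho_\tau$. Moreover, Theorem~\ref{thm:growth} remains true with $|\phi_k|^2$ replaced by $R_k(E)=u_k^2+u_{k+1}^2$, where $Hu=Eu$ and $u_1=1$.

\begin{theorem}\label{thm:SH}\mbox{}

\smallskip\noindent{\bf (A)} Suppose that $\sum_{n\ge2}V_n^2/\log n<\infty$. Then, for a.e.\ $\tau$, the restriction of $\rho_\tau$ to $(-2,2)$ has Hausdorff dimension one.

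\smallskip\noindent{\bf (B)} Let $a_n>0$ be a non-increasing sequence with $\sum_{n\ge2}a_n^2/\log n=\infty$. Then there is a potential with $|V_n|\le a_n$ and $V_n\to0$ for which every $\rho_\tau$ has Hausdorff dimension zero.
\end{theorem}

\begin{theorem}\label{thm:SP}
Let $\gamma=\liminf\,(\log n)^{-1}\sum_{k\le n}V_k^2$.

\smallskip\noindent{\bf (A)} We have
\begin{equation}\label{eq:DK}
\int_{-2}^2\bigl(1-\overline d(E)\bigr)\sqrt{4-E^2}\dd E\le\pi\gamma.
\end{equation}
In particular, if $\gamma=0$, then the restriction of a.e.\ $\rho_\tau$ to $(-2,2)$ has packing dimension one, and hence has no atoms. If $\gamma<2$, then $\rho_\tau$ has a non-zero continuous part for a set of $\tau$ of positive measure.

\smallskip\noindent{\bf (B)} For every $\la>0$, there is a potential with $|V_n|\le\la/\sqrt n$ and $\gamma=\la^2$ with the following properties. If $\la\le\sqrt2$, then $\underline d=\overline d=1-\la^2/2$ a.e.\ on $(-2,2)$, so that~\eqref{eq:DK} is an equality. If $\la>\sqrt2$, then a.e.\ $\rho_\tau$ is atomic.
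\end{theorem}

For random potentials, the transition at the decay $n^{-1/2}$ goes back to Delyon, Simon and Souillard~\cite{DSS}. Kiselev, Last and Simon~\cite{KLS} showed that independent centered $V_n$ of variance $\la^2/n$ give the local dimension $1-\la^2/(4-E^2)$ where this is positive, and point spectrum where it is negative. By Theorem~\ref{thm:SP}, no potential, random or not, produces localization for almost all boundary conditions at a faster rate of decay.

For the Hausdorff dimension, the threshold is different. The two theorems together give a potential $V_n=O((n\log\log n)^{-1/2})$ for which almost all $\rho_\tau$ have Hausdorff dimension zero and packing dimension one on $(-2,2)$.

\subsection{From the circle to the line}\label{sec:line}

Let $M(z)=\int(x-z)^{-1}\dd\rho(x)$. Define $U$ by the second expression in~\eqref{eq:U}, with $F=-\ii M$:
\[
U(E,\delta)=\log\frac{|M(z)+\ii|^2}{4\Im M(z)},\qquad z=E+\ii\delta.
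\]
Define $\underline d$ and $\overline d$ as before. We have $|M|^2\le\Im M/\delta$, and $\Im M\gtrsim\delta$ for bounded $z$. So, for bounded $z$,
\begin{equation}\label{eq:apriori}
0\le U(E,\delta)\le\log\tfrac1\delta+C.
\end{equation}

The measure $\rho_\tau$ corresponds to the function $M/(1+\tau M)$. Since $e^U=\cosh^2(D/2)$, where $D$ is the hyperbolic distance from $M(z)$ to $\ii$, passing from $\rho$ to $\rho_\tau$ changes $U$ by a bounded amount. Formula~\eqref{eq:aver} becomes $\int_\bR\rho_\tau\dd\tau={\rm d}E$, see~\cite{SW}. Relation~\eqref{eq:UF} and the proof of Lemma~\ref{lemma:density} need no changes.

In the proof of Theorem~\ref{thm:growth}, let $t$ range over an interval of length $B$ containing $\operatorname{supp}\rho$. Replace~\eqref{eq:BS} by Carmona's formula~\cite{SimonExp},
\[
\int|Q|^2\dd\rho=\frac1\pi\int_\bR\frac{|Q|^2}{R_k}\dd E,\qquad\deg Q<k.
\]
In~\eqref{eq:Q}, take $Q(s)=\sin(p\arcsin x)/(px)$ with $x=(s-t)/B$ and $p=N-1$; this is a polynomial because $p$ is odd. Finally, $R_k$ is a polynomial of degree $2k$ with $\int R_k\dd\rho=2$. The rest of the proof is unchanged.

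It remains to find a substitute for Lemma~\ref{lemma:major}. Let ${\rm d}\nu=\frac1{2\pi}\sqrt{4-E^2}\dd E$ on $(-2,2)$.

\begin{lemma}\label{lemma:line}
For each $n\ge2$, there is a function $g_n\ge0$ on $(-2,2)$ with
\[
\int g_n\dd\nu\le\frac12\sum_{k\le n}V_k^2+C
\]
such that, whenever $0<E_0<E_1<2$,
\[
U(E,\delta)\le P\bigl[g_n\mathbf 1_{[-E_1,E_1]}\bigr](E+\ii\delta)+C(E_0,E_1),\qquad|E|\le E_0,\quad\tfrac1{n+1}\le\delta<1.
\]
\end{lemma}

\noindent{\em Proof of Lemma~\ref{lemma:line}}:
Let $M_n$ and $U_n$ correspond to the potential $V_1,\ldots,V_n,0,0,\ldots$ Both $M(z)$ and $M_n(z)$ lie in the image of the upper half-plane under the composition of the maps $w\mapsto1/(V_k-z-w)$, $1\le k\le n$. Two consecutive maps send the half-plane to a disk which is hyperbolically congruent to the disk with diameter $[\ii\delta,\ii(\delta+1/\delta)]$. Its pseudo-hyperbolic radius is $(\sqrt{1+\delta^2}+\delta)^{-2}\le e^{-\delta}$. By~\eqref{eq:G}, the radius for the whole composition is at most $e^{-\delta[n/2]}\le e^{-1/4}$. Hence $U\le U_n+C$ for $\delta\ge1/(n+1)$.

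The function $M_n$ is continuous up to $(-2,2)$ and has positive imaginary part there. So $U_n$ is subharmonic in the upper half-plane and has continuous boundary values $g_n$ on $(-2,2)$. It satisfies~\eqref{eq:apriori} uniformly in $n$. The maximum principle in the rectangle $(-E_1,E_1)\times(0,1)$ gives
\[
U_n\le P\bigl[g_n\mathbf 1_{[-E_1,E_1]}\bigr]+\log\frac C{|z-E_1|\,|z+E_1|}\,,
\]
which proves the second assertion. For the first one, write
\[
g_n=\log\frac{\sqrt{4-E^2}}{2\Im M_n}+\log\frac{|M_n+\ii|^2}{2\sqrt{4-E^2}}\,.
\]
The $P_2$ sum rule of Killip and Simon~\cite{KS} says that the $\nu$-integral of the first term, plus a non-negative contribution of the eigenvalues, equals $\frac12\sum_{k\le n}V_k^2$. The integral of the second term is bounded above by a numerical constant, since the set $\{E\colon|M_n(E)|>y\}$ has length $\lesssim1/y$. \hfill$\Box$

\medskip
The constructions below use the standard Pr\"ufer variables. Let $0<k<\pi$ and $s=1/(2\sin k)$, and let $u$ be a real solution of $u_{n+1}+u_{n-1}+W_nu_n=2u_n\cos k$. Define complex numbers $y_n$ by $u_n=\Re y_n$ and $u_{n-1}=\Re(e^{-\ii k}y_n)$. Then $|y_n|^2\simeq u_n^2+u_{n-1}^2$, locally uniformly in $k$, and
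\begin{equation}\label{eq:Prufer}
y_{n+1}=e^{\ii k}\bigl(y_n+2\ii sW_n\Re y_n\bigr).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:SH}}

\subsubsection{Proof of (A)}
Repeat the proof of Theorem~\ref{thm:H}(A) with $\omega(s)=s$, using Lemma~\ref{lemma:line} in place of Lemma~\ref{lemma:major}, and $1+\sum_{k\le n}V_k^2$ in place of $\Omega_n$. We get $U(E,\delta)=o(\log\frac1\delta)$ a.e.\ on $[-E_0,E_0]$, for each $E_0<2$. That is, $\underline d=1$ a.e.\ on $(-2,2)$. \hfill$\Box$

\subsubsection{Proof of (B)}
The barriers will be resonant blocks of Wigner--von Neumann type. Replacing $a_n$ by $\min(a_n,n^{-1/4})$, we may assume that $a_n\to0$; by Cauchy's condensation test, the series still diverges.

Fix an integer $A\ge2$ and let $\mathcal E_A=\{1/A\le|E|\le2-1/A\}$. The constants below depend only on $A$. Let $2\cos k\in\mathcal E_A$, let $\eps>0$ be small, and suppose that $V_n=\eps\cos2kn$ on a block of integers. Take $E=2\cos k+\eps\eta$ with $|\eta|\le\frac14$. Then~\eqref{eq:Prufer} holds with $W_n=\eps(\cos2kn-\eta)$, and the numbers $x_n=e^{-\ii kn}y_n$ satisfy
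\[
x_{n+1}=x_n+\ii sW_n\bigl(x_n+\bar x_ne^{-2\ii kn}\bigr).
\]
The partial sums of $e^{2\ii kn}$ and $e^{4\ii kn}$ are bounded. Therefore, with $p=[\eps^{-1/2}]$,
\[
x_{n+p}=x_n+\ii s\eps p\,\bigl(\tfrac12\bar x_n-\eta x_n\bigr)+O(\eps|x_n|).
\]
Since $s\ge\frac12$, for small $\eps$ it follows that
\[
\Im x_{n+p}^2-\Im x_n^2=s\eps p\,\bigl(|x_n|^2-2\eta\Re x_n^2\bigr)+O(\eps|x_n|^2)\ge\tfrac15\eps p\,|x_n|^2.
\]
Start with $x_n^2=\ii$. Then every $p$ steps multiply $\Im x_n^2$ by at least $e^{\eps p/6}$. So, for large $N$, a block of length at most $7A\eps^{-1}\log N$ has a transfer matrix of norm $\gtrsim N^{A/2}$. This holds for all $E$ in an interval of length $\eps/2$, whose center we may choose freely in $\mathcal E_A$.

Let $N$ run over large powers of $2$, and take $\eps=a_{2N}$ on $[N,2N)$. The series $\sum_NNa_{2N}^2/\log N$ diverges, even after we drop the terms with $a_{2N}<N^{-3/4}$. For the remaining $N$, the interval $[N,2N)$ has room for at least $N\eps/(8A\log N)$ blocks. The corresponding intervals of energies have total length at least $N\eps^2/(16A\log N)$. Hence finitely many blocks, placed as far out as we wish, serve all of $\mathcal E_A$. We do this for $A=2,3,\ldots$ in turn, and put $V_n=0$ outside the blocks.

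Fix $\tau$ and absorb it in $V_1$. Let $u$ and $v$ be the solutions at energy $E$ with $(u_0,u_1)=(0,1)$ and $(v_0,v_1)=(1,0)$, and write $\|u\|_L^2=\sum_{n=1}^Lu_n^2$. Since $\int u_n^2\dd\rho=1$, we have $\|u\|_L=O(L)$ for $\rho$-a.e.\ $E$. The norm of the transfer matrix of a block is at most the product of the norms of the transfer matrices from the origin to its two ends. So, for $\rho$-a.e.\ $E$ with $0<|E|<2$, we have $\log\|v\|_L/\log L\to\infty$ along a sequence of integers $L\to\infty$.

By the Jitomirskaya--Last inequality~\cite[Theorem~1.1]{JL},
\[
|M(E+\ii\delta)|\simeq\frac{\|v\|_L}{\|u\|_L}\qquad\text{when}\quad2\delta\,\|u\|_L\|v\|_L=1.
\]
Along our sequence, $e^U\gtrsim|M|\simeq\delta^{-1}\|u\|_L^{-2}=\delta^{-1+o(1)}$. Hence $\underline d(E)=0$. Since $V_n\to0$, the rest of the spectrum is countable. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:SP}}

\subsubsection{Proof of (A)}
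On $[-E_1,E_1]$, the functions $P[\nu](x+\ii/n)$ converge uniformly to the density of $\nu$, which is bounded away from zero there. By Lemma~\ref{lemma:line} and Fubini's theorem,
\[
\int_{-E_0}^{E_0}U(E,1/n)\dd\nu(E)\le\bigl(\tfrac12+o(1)\bigr)\sum_{k\le n}V_k^2+O(1).
\]
Divide by $\log n$, apply Fatou's lemma, and let $E_0\to2$. We get $\int(1-\overline d)\dd\nu\le\gamma/2$, which is~\eqref{eq:DK}.

If $\gamma=0$, then $\overline d=1$ a.e.\ on $(-2,2)$. If $\gamma<2$, then the set $\{\overline d>0\}$ has positive length, and it contains no atom of any $\rho_\tau$. Both remaining assertions follow by averaging over $\tau$. \hfill$\Box$

\subsubsection{Proof of (B)}
We adapt the computation of~\cite{KLS} to random dipoles. Let $V_{2j-1}=-V_{2j}=v_j$, where $v_j=\pm\la/\sqrt{2j}$ with independent equiprobable signs. Then $|V_n|\le\la/\sqrt n$ and $\gamma=\la^2$.

Fix $E=2\cos k$ with $e^{8\ii k}\ne1$, take the solution with $(u_0,u_1)=(0,1)$, and put $w_j=\bar y_{2j-1}/y_{2j-1}$. Two steps of~\eqref{eq:Prufer} give
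\[
\frac{y_{2j+1}}{y_{2j-1}}=e^{2\ii k}\Bigl(1-v_je^{-\ii k}w_j+\beta v_j^2(1+w_j)\Bigr),\qquad\beta=\ii se^{-\ii k}.
\]
Since $\Re\beta=\frac12$,
\[
\log\Bigl|\frac{y_{2j+1}}{y_{2j-1}}\Bigr|^2=v_j^2-2v_j\Re(e^{-\ii k}w_j)+v_j^2\Re\bigl(2\beta w_j-e^{-2\ii k}w_j^2\bigr)+O(j^{-3/2}).
\]
The second term is a martingale difference of size $O(j^{-1/2})$. As $\sum1/(j\log^2j)<\infty$, its partial sums are almost surely $o(\log j)$. Furthermore, $w_{j+1}=e^{-4\ii k}w_j+O(j^{-1/2})$, so summation by parts shows that the series $\sum v_j^2w_j$ and $\sum v_j^2w_j^2$ converge. Thus, almost surely,
\[
\log R_n(E)=\sum_{j\le n/2}v_j^2+o(\log n)=\Bigl(\frac{\la^2}2+o(1)\Bigr)\log n.
\]
By Fubini's theorem, there is a choice of signs for which this holds for a.e.\ $E\in(-2,2)$. The spectrum outside $(-2,2)$ is countable. Both assertions now follow from Theorem~\ref{thm:growth}, in the form given in Section~\ref{sec:line}. \hfill$\Box$

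\end{document}
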